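\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{fullpage}
\usepackage[colorlinks,citecolor=red,linkcolor=blue,urlcolor=black]{hyperref}

\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\GO}{GO}
\DeclareMathOperator{\PGO}{PGO}
\DeclareMathOperator{\Or}{O}
\DeclareMathOperator{\Sn}{Sn}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ob}{ob}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rema}[thm]{Remark}

\begin{document}

\title[The norm principle for quaternionic spinor groups]{The norm principle for spinor groups of quaternionic skew-hermitian forms}
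\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $h$ be a regular skew-hermitian form over a quaternion algebra over a field $K$ of characteristic different from $2$. Soofiani's ``Hensel's lemma'' asserts the norm principle for $\Spin(h)$ when $K$ is complete and discretely valued, provided that the principle is known over the finite extensions of the residue field. We give a short proof that needs neither the valuation nor the hypothesis on the residue field. Thus the norm principle holds for $\Spin(h)$ over every field of characteristic different from $2$.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\mathbf G$ be a semisimple group over a field $K$, with center $Z$. For a field $F\supseteq K$, write $\alpha_F\colon H^1(F,Z)\to H^1(F,\mathbf G)$ for the natural map. The source of $\alpha$ has corestriction maps, while its target in general has none. The norm principle asks whether the kernel is nevertheless stable under corestriction.

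\begin{defi}
The \emph{norm principle} holds for $\mathbf G$ over a finite separable extension $L/K$ if $\cores_{L/K}(\Ker\alpha_L)\subseteq\Ker\alpha_K$. It holds for $\mathbf G$ if it holds over every such extension.
\end{defi}

This formulation goes back to Gille \cite{G93}. It is a cohomological form of Merkurjev's norm principle \cite{M} for homomorphisms from reductive groups to tori; see \cite[\S2.1]{BCM}. Gille \cite{G97} and Merkurjev \cite{M} proved the principle for $R$-trivial elements. Barquero and Merkurjev \cite{BM} proved it for groups with no factor of type $D_n$ ($n\ge4$), $E_6$ or $E_7$. In type $D_n$, Bhaskhar \cite{B} reduced it to the question of whether a certain scalar is a spinor norm.

For spinor groups of quadratic forms, Bhaskhar, Chernousov and Merkurjev \cite{BCM} showed that the principle ascends from the residue field to a complete discretely valued field. Scavia \cite{Sc} has recently proved it for these groups over all fields of characteristic different from $2$. For forms over quaternion algebras, Soofiani's main theorem reads as follows. Skew-hermitian forms are always regular, and are taken with respect to the canonical involution.

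\begin{thm}[{\cite[Theorem~1.5]{So}}]\label{hensel}
Let $K$ be a complete discretely valued field whose residue field $k$ has characteristic different from $2$. Suppose that, over each finite extension of $k$, the spinor groups of all skew-hermitian forms over quaternion algebras satisfy the norm principle. Then so do the spinor groups of all skew-hermitian forms over quaternion $K$-algebras.
\end{thm}

We obtain Theorem \ref{hensel} as a special case of an unconditional statement.

\begin{thm}\label{main}
Let $K$ be any field of characteristic different from $2$, let $D$ be a quaternion $K$-algebra, split or not, and let $h$ be a skew-hermitian form over $D$. Then the norm principle holds for $\Spin(h)$.
\end{thm}

For split $D$ this is Scavia's theorem, and for nonsplit $D$ it appears to be new. It covers all absolutely simple simply connected groups of type $D_n$ with $n$ odd, since an algebra of degree $2n$ with an orthogonal involution then has index at most $2$.

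The argument of \cite{So} reduces to anisotropic forms and applies Larmour's decomposition. It then branches according to the ramification of $L$, $D$, $h$ and a multiplier, the splitting of $D_L$, the discriminant, and the parity of the rank. It relies on the main theorems of \cite{BM} and \cite{BCM}, on Karpenko's hyperbolicity theorem, and on Merkurjev's computation of $R$-equivalence in adjoint groups. None of this is needed here, and neither is Scavia's theorem. The only norm principle we quote is the one for spinor norms. We also avoid a step of \cite{So} that overlooks improper similitudes; see Remark \ref{improper}.

Here is the idea. Let $L/K$ be quadratic, with conjugation $g\mapsto\bar g$. The obstruction attached to a similitude $g$ of $h_L$ is a square class, which can ramify only along the hypersurface $\Nrd(g+\bar g)=0$. It suffices to show that, on a suitable family, this hypersurface is the divisor of a spinor norm. That is a statement about a cycle class, and it can be tested over the conic of $D$, where $D$ splits. There we can make $g$ self-adjoint without changing the outcome. For self-adjoint $g$, the class to be tested is the canonical class of a smooth variety. Finally, a canonical class pushes forward to a discriminant, and a discriminant is a norm up to sign.

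The use of a self-adjoint similitude together with its conjugate is the key idea of \cite{Sc}. The factorization that produces such a similitude is found in \cite{V}. Both require isometries that need not exist when $D$ is a division algebra. The passage to the conic and the computation with cycles are what we add. The link between spinor norms and closed points of the involution variety comes from \cite{M}.

Section \ref{red} contains the standard reductions, and Section \ref{obs} describes the obstruction. Section \ref{family} constructs the family of similitudes. Section \ref{tech} relates cycle classes to spinor norms, and Section \ref{comp} computes the relevant class. Theorem \ref{main} is proved in Section \ref{final}.

\section{Gille's norm principle, and reduction to quadratic extensions}\label{red}

Let $n$ be the rank of $h$. If $n=1$, then $\Spin(h)$ is commutative and there is nothing to prove, so we assume $n\geq2$. Let $A=M_n(D)$, and let $\sigma$ be the orthogonal involution adjoint to $h$. Let $\GO(h)$ be the group of similitudes, with multiplier $\mu(g)=\sigma(g)g$. Its identity component $G=\GO^+(h)$ consists of the proper similitudes. Our reference for these groups is \cite{KMRT}.

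The center $Z$ of $\Spin(h)$ is an extension of the center of $\Or^+(h)$ by the kernel of $\Spin(h)\to\Or^+(h)$. This gives an exact sequence
\[
H^1(-,\mu_2)\xrightarrow{\ i\ }H^1(-,Z)\xrightarrow{\ j\ }H^1(-,\mu_2).
\]
Let $\partial\colon G(-)\to\PGO^+(h)(-)\to H^1(-,Z)$ be the connecting homomorphism. Then $j\partial(g)$ is the square class of $\mu(g)$. All this holds in the \'etale cohomology of any $K$-scheme.

For a field $F\supseteq K$, let $\Sn(F)\subseteq F^*$ be the group of spinor norms of $\Or^+(h)(F)$; it contains $F^{*2}$. Hilbert's Theorem 90 and the exact cohomology sequences give
\[
\Ker\alpha_F=\partial(G(F)),\qquad \Sn(F)=\{b\in F^* : i(b)\in\Ker\alpha_F\}.
\]
In particular $\Ker\alpha_F$ is a group.

\begin{thm}[Gille]\label{gille}
If $F'/F$ is finite and separable, then $N_{F'/F}(\Sn(F'))\subseteq\Sn(F)$.
\end{thm}

\begin{proof}
This is \cite[Th\'eor\`eme~A]{G97} for the isogeny $\Spin(h)\to\Or^+(h)$, whose target is rational by the Cayley transform.
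\end{proof}

The second half of the next proof is the Sylow argument of \cite[Theorem~2.7]{BCM} and \cite[Theorem~4.3]{So}.

\begin{lem}\label{reduction}
It suffices to prove Theorem \ref{main} for quadratic extensions of fields of characteristic zero.
\end{lem}

\begin{proof}
Let $L/K$ be finite and separable, let $g\in G(L)$, and put $w=\cores_{L/K}\partial(g)$.

If $K$ has positive characteristic, choose a complete discrete valuation ring $\mathcal O$ of characteristic zero with residue field $K$. Lift $D$, $h$ and the \'etale algebra $L$ to $\mathcal O$, and lift $g$ by smoothness. This lifts $\alpha_K(w)$ to a $\Spin(h)$-torsor over $\mathcal O$. The theorem in characteristic zero says that this torsor is generically trivial. A generically trivial torsor under a reductive group over a discrete valuation ring is trivial \cite{N,Guo}. Hence $\alpha_K(w)=1$.

Now let $K$ have characteristic zero, and assume the quadratic case. In a Galois closure of $L/K$, let $M$ be the fixed field of a Sylow $2$-subgroup. Then $[M:K]$ is odd, and each factor of $L\otimes_KM$ is a tower of quadratic extensions of $M$. So $w_M\in\Ker\alpha_M$. If $\nu\in K^*$ represents $j(w)$, it follows that $\nu$ is the multiplier of a proper similitude over $M$.

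Forms that become isometric in an extension of odd degree are isometric \cite{BL}, so $\nu=\mu(g_0)$ for some similitude $g_0$ over $K$. We may take $g_0$ proper. Indeed, otherwise $h_M$ has an improper isometry, which forces $D_M$ to be split \cite[\S13.C]{KMRT}. Then $D$ is split, and we can multiply $g_0$ by a reflection.

Thus $w=\partial(g_0)\,i(b)$ with $b\in K^*\cap\Sn(M)$. Theorem \ref{gille} gives $b^{[M:K]}\in\Sn(K)$. Hence $b\in\Sn(K)$ and $w\in\Ker\alpha_K$.
\end{proof}

\section{The obstruction and its ramification}\label{obs}

\subsection{Notations} From now on $K$ has characteristic zero.

\begin{itemize}
\item $L=K(\sqrt d)$ is a quadratic field extension, a bar denotes its conjugation, and $K^a$ is an algebraic closure of $L$.

\item $RW=R_{L/K}(W_L)$ is the Weil restriction attached to a $K$-variety $W$. Over $K^a$, a point of $RW$ is a pair $(w,\bar w)$ of independent points of $W$.

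\item $(V,q)$ is a quadratic space of dimension $2n$ over $K^a$, with bilinear form $\langle\ ,\ \rangle$, such that $A\otimes K^a=\End(V)$ and $\sigma$ is adjoint to $q$. The variety of its nonzero isotropic vectors is $\widehat X$.

\item $X$ is the involution variety of $(A,\sigma)$ \cite{T}. It is the $K$-form of the quadric of isotropic lines in $V$, and has dimension $2n-2$.

\item A field $F\supseteq K$ is called \emph{isotropic} if $X(F)\neq\emptyset$. This means that $D_F$ is split and $h_F$ corresponds to an isotropic quadratic form. In that case $\Sn(F)=F^*$.

\item $C$ is the conic of $D$. It carries a vector bundle $\mathcal V$ with $\End(\mathcal V)=A\otimes\mathcal O_C$, which becomes $V\otimes\mathcal O(1)$ over $K^a$ \cite[\S8.4]{Q}. The involution $\sigma$ is adjoint to a quadratic form on $\mathcal V$, again written $q$, with values in the line bundle $\omega_C^{-1}$ of degree $2$. The projection $C\times X\to C$ is the bundle of isotropic lines in $\mathcal V$.

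\item $\ell\subset\mathcal V$ is the tautological line bundle on $C\times X$, and $\eta=c_1(\ell)$. Note that $\eta$ has degree $1$ on the fibers of $C\times X\to X$.

\item $I\subset\GO(h)$ is the variety of similitudes $r$ of reduced trace zero with $\sigma(r)=r$. Over $K^a$, an element of $I$ with multiplier $\kappa^2$ is determined by its $\kappa$-eigenspace, which is an arbitrary nondegenerate $n$-dimensional subspace of $V$. So $\mu\colon I\to\mathbb G_m$ is smooth, and $\Or^+(h)$ acts transitively on its geometric fibers by conjugation.

\item $\Ch_k$ is the Chow group of $k$-cycles modulo $2$. We use only the basic operations of \cite[Chapters~1--6]{F}.
\end{itemize}

\subsection{A hypersurface} Let $\Delta\subset RG$ be the reduced hypersurface $\Nrd(g+\bar g)=0$. Define a closed $K$-subscheme
\[
\widetilde\Delta=\{(g,\ell):(g+\bar g)\ell=0\}\subset R\GO(h)\times X .
\]

\begin{lem}\label{Delta}
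The scheme $\widetilde\Delta$ is smooth of codimension $2n-1$. The hypersurface $\Delta$ is irreducible, and the part of $\widetilde\Delta$ over $RG$ maps birationally onto it.
\end{lem}

\begin{proof}
We work over $K^a$. The map $(g,\bar g,x)\mapsto(gx,\bar gx)\in\widehat X\times\widehat X$ is smooth, and $\widetilde\Delta$ is defined by the inverse image of the antidiagonal. This proves the first claim.

The part $\widetilde\Delta^+$ over $RG$ is isomorphic to $G\times\{(c,\ell):c\in G,\ c|_\ell=-1\}$. It is irreducible, because $G$ is transitive on $X$ and the stabilizer in $G$ of an isotropic vector is connected.

If $(g+\bar g)x=0$, then $(\mu(g)-\mu(\bar g))\,q(x)=0$. So away from the hypersurface $\mu(g)=\mu(\bar g)$, the fiber of $\widetilde\Delta^+$ is the whole projective space of $\Ker(g+\bar g)$. That hypersurface is irreducible and contains $1\notin\Delta$, so it contains no component of $\Delta$. Therefore $\Delta$ is the image of $\widetilde\Delta^+$. The two have the same dimension, so the general fiber is a projective space of dimension zero.
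\end{proof}

\subsection{The obstruction} For a field $F\supseteq K$, consider the homomorphism
\[
\ob_F\colon RG(F)=G(F\otimes_KL)\longrightarrow H^1(F,Z)/\Ker\alpha_F,\qquad g\longmapsto\cores\,\partial(g).
\]
We have to show that $\ob_K$ is trivial. Observe that $\ob_L$ is trivial, since $L\otimes_KL=L\times L$. The next lemma puts the scalar obstruction of \cite{B} in a family.

\begin{lem}\label{beta}
Let $\Omega=RG\smallsetminus\Delta$. There is a class $\beta\in H^1(\Omega,\mu_2)$ such that $i(\beta(g))$ represents $\ob_F(g)$ for every $F$ and every $g\in\Omega(F)$.
\end{lem}

\begin{proof}
Let $g$ be the universal point over $\Omega$, and put $\lambda=\mu(g)$. The elements $a=g+\bar g$ and $a'=\bar\lambda g+\lambda\bar g$ are fixed by conjugation, and
\[
a'\sigma(a')=\lambda\bar\lambda\,\bigl(\lambda+\bar\lambda+g\sigma(\bar g)+\bar g\sigma(g)\bigr)=\lambda\bar\lambda\,a\sigma(a).
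\]
So $\theta=a^{-1}a'$ is a similitude over $\Omega$ with multiplier $\lambda\bar\lambda$. It is proper, because $\Omega$ is connected and $\theta(1)=1$. The class $\cores\,\partial(g)\cdot\partial(\theta)^{-1}\in H^1(\Omega,Z)$ is killed by $j$, and is therefore of the form $i(\beta)$.
\end{proof}

\section{A family of similitudes over the conic}\label{family}

Fix a maximal torus $S\subset G_L$. An $n$-tuple $e$ of sections of $\mathcal V$, over any $C$-scheme, will be called a \emph{frame} if its Gram determinant vanishes nowhere. A frame defines an isometry $\tau_e$, equal to $1$ on the span of $e$ and to $-1$ on the orthogonal complement.

\begin{lem}\label{frames}
There are a dense open subset $C^\circ\subset C$, a frame $e_0$ over $C^\circ$ and a frame $e$ over $C^\circ_L$ such that:
\begin{enumerate}
\item every point of $C\smallsetminus C^\circ$ has isotropic residue field;
\item $\omega_C$ is trivial on $C^\circ$;
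\item $t\,\tau_e(c)\in I$ for all points $t$ of $S$ and $c$ of $C^\circ_L$.
\end{enumerate}
\end{lem}

\begin{proof}
The $2n$ weight lines of $S$ in $V$ are isotropic, and they pair off into mutually orthogonal hyperbolic planes $P_1,\dots,P_n$. The Galois group of $K^a/L$ permutes the projectors $\pi_k$ onto these planes. So their span has a basis $\epsilon_1,\dots,\epsilon_n$ in $A_L$. For $v\in H^0(C_L,\mathcal V_L)$, put $e=(\epsilon_1v,\dots,\epsilon_nv)$. Over $K^a$, it has the same span as $(\pi_1v,\dots,\pi_nv)$.

In a basis of weight vectors, the coordinates of $v$ are $2n$ linear forms on $C_{K^a}=\mathbb P^1$. Their product is the Gram determinant of $e$, up to a nonzero constant. Likewise $\bar v$ gives $2n$ linear forms, relative to the conjugate torus. The sections $v$ are the $K$-points of an affine space, in which these $4n$ forms vary independently over $K^a$. We can thus choose $v$ so that they are pairwise non-proportional.

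Let $\Theta\subset C_L$ be the finite zero set of the Gram determinant. No $\pi_kv$ vanishes anywhere, so $e(c)$ is linearly independent for every $c$. For $c\in\Theta$ its span is degenerate, and hence the residue field of $c$ is isotropic. Moreover $\Theta$ is disjoint from $\overline\Theta$. So each $c\in\Theta$ has the same residue field as its image in $C$. We remove these images from $C$.

For $c\notin\Theta$, the isometry $\tau_e(c)$ restricts to a reflection of each $P_k$. Thus the similitude $t\tau_e(c)$ exchanges the two isotropic lines of each $P_k$. It is therefore self-adjoint of trace zero, which is (3).

Construct $e_0$ in the same way from a maximal $K$-torus of $G$ and a section $v_0\in H^0(C,\mathcal V)$. Choose $v_0$ with pairwise non-proportional coordinates and with $q(v_0)\neq0$. Remove from $C$ the zeros of the Gram determinant of $e_0$ and the zeros of $q(v_0)$. Their residue fields are isotropic, and $q(v_0)$ trivializes $\omega_C^{-1}$ on what remains.
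\end{proof}

By \cite[Proposition~1.3]{CS}, there is a surjection of $L$-tori $S'\to S$ with quasi-trivial kernel such that $S'$ is coflasque. This means that the character lattice of $S'$ has trivial $H^1$ over every finite extension of $L$. The map $S'(L)\to S(L)$ is onto by Hilbert's Theorem 90. Put
\[
H=\Spin(h)_L\times S',\qquad B=R_{L/K}(H),\qquad m=\dim B,\qquad T=B\times C^\circ .
\]
We write the points of $B$ as pairs $(s,t)$, and use the same letters for the images of $s$ and $t$ in $RG$. Define morphisms $\gamma\colon B\to RG$ and $r\colon T\to RI$ by
\begin{equation}\label{gr}
\gamma=s\,t\,s^{-1},\qquad r=s\,t\,\tau_e\,s^{-1}=\gamma\,\tau_{se}.
\end{equation}
Since $\gamma(1)=1\notin\Delta$, the divisor $\gamma^*\Delta$ on $B$ is defined.

\begin{lem}\label{B}
\leavevmode
\begin{enumerate}
\item Every unit on $B$ is a constant times a character, and $\Pic(B_F)=0$ for every finite extension $F/K$. In particular $\omega_B$ and $\omega_T$ are trivial.
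\item The morphism $T\to RI\times C^\circ$ defined by $r$ is smooth.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The first statement is Rosenlicht's lemma. The group $B$ is the product of a simply connected group and the torus $R_{L/K}(S')$. So $\Pic(B_F)$ is the $H^1$ over $F$ of the character lattice of that torus \cite[\S6]{Sa}. It vanishes by Shapiro's lemma.

(2) On a geometric fiber over $C^\circ$, the morphism is a product of two maps of the form $(s,t)\mapsto st\tau s^{-1}\in I$. Conjugation is transitive on the fibers of $\mu\colon I\to\mathbb G_m$, and $\mu(st\tau s^{-1})=\mu(t)$ is a nontrivial character. Hence the differential is everywhere surjective.
\end{proof}

\section{A technical lemma on cycles}\label{tech}

Let $\mathfrak N\subseteq K(B)^*$ be the subgroup generated by the squares and by the norms from finite isotropic extensions of $K(B)$. Put
\[
\Lambda=\Div(B)/\dv(\mathfrak N).
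\]
We have $2\Lambda=0$, because $\Pic(B)=0$. Our aim is to show that $\gamma^*\Delta=0$ in $\Lambda$.

Let $Y$ be a projective $T$-scheme and $\zeta$ an $(m-1)$-cycle on $Y$. Push $\zeta$ forward to $T$, extend the result to a cycle on $B\times C$, and push that forward to $B$. The class $\delta(\zeta)\in\Lambda$ so obtained does not depend on the extension. Indeed, for $c\notin C^\circ$, every divisor on $B\times c=B_{K(c)}$ is principal. Its direct image on $B$ is then the divisor of a norm from the isotropic field $K(c)(B)$. By construction, $\delta$ is compatible with push-forward along $T$-morphisms.

\begin{lem}\label{delta}
Suppose that all residue fields of $Y$ are isotropic.
\begin{enumerate}
\item The map $\delta$ induces a homomorphism $\Ch_{m-1}(Y)\to\Lambda$.
\item If $Y$ is smooth of pure dimension $m$, then $\delta(c_1(\omega_Y))=0$.
\end{enumerate}
\end{lem}

\begin{proof}
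Let $W\subseteq Y$ be an integral closed subscheme of dimension $m$. Extend its normalization to a normal variety $W'$, projective over $B\times C$, and let $p\colon W'\to B$ be the projection. Then $\delta$ of a divisor on the normalization can be computed by extending the divisor to $W'$ and applying $p_*$.

(1) Let $f\in K(W)^*$. By \cite[Proposition~1.4]{F}, $p_*\dv(f)$ is the divisor of $N_{K(W)/K(B)}(f)$ if $p$ is dominant, and is zero otherwise. As $K(W)$ is isotropic, it vanishes in $\Lambda$.

(2) Let $W$ be a component of $Y$. We need a canonical divisor $\mathfrak k$ on $W'$ with $p_*\mathfrak k=0$ in $\Lambda$.

Suppose $p$ is dominant. Let $\mathfrak k$ be the divisor of the pull-back of a nowhere vanishing $m$-form on $B$. The coefficient of a prime divisor $P$ in $p_*\mathfrak k$ is $\sum_{w|P}(e_w-1)f_w$, where $e_w$ and $f_w$ are the ramification indices and residue degrees. This is the valuation of the discriminant ideal at $P$. Write $K(W)=K(B)(z)$, and let $\phi$ be the minimal polynomial of $z$. The power basis has discriminant $\pm N_{K(W)/K(B)}(\phi'(z))$, and a change of basis multiplies it by a square. So $p_*\mathfrak k$ is congruent modulo $2$ to the divisor of a norm from $K(W)$.

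Suppose $p$ is not dominant. Then $p_*\mathfrak k=0$ unless $p(W')$ is a divisor $P$. In that case the coefficient of $P$ is the canonical degree of the generic fiber of $W'\to P$. This fiber is a smooth projective curve, so the degree is even.
\end{proof}

\section{Reduction to self-adjoint similitudes, and a canonical class}\label{comp}

A morphism $f\colon T\to R\GO(h)$ gives a class $f^*[\widetilde\Delta]\in\Ch_m(T\times X)$, by pull-back along the morphism of smooth varieties $f\times\mathrm{id}_X$. Put
\[
\rho(f)=\delta\bigl(\eta\cdot f^*[\widetilde\Delta]\bigr)\in\Lambda .
\]
Regarding $\gamma$ as a morphism on $T$, we shall prove that
\begin{equation}\label{chain}
\gamma^*\Delta=\rho(\gamma)=\rho(r)=0\qquad\text{in }\Lambda .
\end{equation}

\subsection{Reduction to self-adjoint similitudes}

\begin{lem}\label{first}
We have $\gamma^*\Delta=\rho(\gamma)=\rho(r)$ in $\Lambda$.
\end{lem}

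\begin{proof}
By Lemma \ref{Delta}, the direct image of $[\widetilde\Delta]$ on $RG$ is $[\Delta]$. Refined pull-back commutes with proper push-forward \cite[Theorem~6.2 and \S6.6]{F}. So the pull-back of $[\widetilde\Delta]$ to $B\times X$ is represented by a cycle $\zeta$ whose direct image on $B$ is the divisor $\gamma^*\Delta$. Since $\eta$ has degree $1$ on the fibers of $C\times X\to X$, the class $\eta\cdot(\zeta\times C)$ is represented by a cycle with direct image $\zeta$. This proves the first equality.

Let $\mathcal E\to T$ be the scheme of frames in $\mathcal V\otimes_KL$. It is open in a vector bundle over $T$. Hence every cycle class on $\mathcal E\times X$ comes from $T\times X$ \cite[Propositions~1.8 and~1.9]{F}, and has the same restriction along any two sections of $\mathcal E$. Apply this to the sections $se$ and $e_0$, and to the pull-back of $[\widetilde\Delta]$ by the morphism $e'\mapsto\gamma\tau_{e'}$. In view of \eqref{gr}, we get $\rho(r)=\rho(\gamma\tau_0)$, where $\tau_0=\tau_{e_0}$.

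Now $\bar\tau_0=\tau_0$ and $\tau_0^2=1$. So the automorphism $(g,\ell)\mapsto(g\tau_0,\tau_0\ell)$ over $C^\circ$ preserves $\widetilde\Delta\times C^\circ$. Consequently $(\gamma\tau_0)^*[\widetilde\Delta]$ is the image of $\gamma^*[\widetilde\Delta]$ under the $T$-automorphism $\ell\mapsto\tau_0\ell$ of $T\times X$. This automorphism preserves $\eta$ and $\delta$, whence $\rho(\gamma\tau_0)=\rho(\gamma)$.
\end{proof}

\subsection{Stable isotropic planes} By Lemma \ref{frames}(2), we may regard $q$ as a form with values in the structure sheaf of $C^\circ$. Let $X_2\to C^\circ$ be the bundle of totally isotropic planes $U\subset\mathcal V$, and put $U'=U^\perp/U$. Its relative tangent bundle has rank $4n-7$, and fits in an exact sequence
\begin{equation}\label{tangent}
0\longrightarrow\Hom(U,U')\longrightarrow\mathcal T_{X_2/C^\circ}\longrightarrow(\det U)^{-1}\longrightarrow0 .
\end{equation}
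Let $\Gamma\subset I\times X_2$ be the scheme of pairs $(r,U)$ such that $r$ preserves $U$ and has trace zero on it.

\begin{lem}\label{smooth}
\leavevmode
\begin{enumerate}
\item The projection $\Gamma\to X_2$ is smooth.
\item Over $K^a$, the map $I\times\widehat X\to\widehat X\times\widehat X$, $(r,x)\mapsto(x,rx)$, is smooth wherever $x$ and $rx$ are linearly independent.
\end{enumerate}
\end{lem}

\begin{proof}
Over any $K^a$-scheme, let $U$ be a subbundle of rank $2$ in $V$. Let $\phi$ be an automorphism of $U$ of trace zero that is self-adjoint for $q|_U$. We claim that the scheme of elements of $I$ extending $\phi$ is smooth over the base. \'Etale locally, $\phi$ has eigenvalues $\pm\kappa$, with mutually orthogonal eigenlines $u_\pm$. An extension is determined by its $\kappa$-eigenbundle, which is any nondegenerate subbundle of rank $n$ lying between $u_+$ and $u_-^\perp$. These form an open subset of a Grassmann bundle, proving the claim.

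For (1), take $U$ totally isotropic, so that $\phi$ is an arbitrary automorphism of trace zero. For (2), take $U$ spanned by independent vectors $x,y\in\widehat X$, with $\phi x=y$ and $\phi y=\lambda x$ for an arbitrary unit $\lambda$.
\end{proof}

Let $Y\subset T\times_{C^\circ}X_2$ be the closed subscheme where the similitude $r$ of \eqref{gr} preserves $U\otimes_KL$ and has trace zero on it. It is projective over $T$, and all its residue fields are isotropic.

\begin{lem}\label{canonical}
The scheme $Y$ is smooth of pure dimension $m$, and $\omega_Y\cong(\det U)^{-1}$.
\end{lem}

\begin{proof}
The scheme $\Gamma$ is open and closed in the fixed locus of the involution $(r,U)\mapsto(r,rU)$ of $I\times X_2$. Its normal bundle $\mathcal N$ is therefore the $(-1)$-eigenbundle of $r$ on $\mathcal T_{X_2/C^\circ}$.

On the quotient in \eqref{tangent}, $r$ acts by $\mu(r)/\det(r|_U)=-1$. In the subbundle, the $(-1)$-eigenbundle consists of the maps $U\to U'$ that anticommute with $r$. Now $U$ and $U'$ are locally free, of ranks $1$ and $n-2$, over the quadratic \'etale algebra $\mathcal O\oplus\mathcal Or$. The maps in question are the semilinear ones. They form a bundle of rank $2n-4$ with determinant $(\det U)^{2-n}\otimes\det U'$. Hence
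\[
\operatorname{rank}\mathcal N=2n-3,\qquad\det\mathcal N\cong(\det U)^{1-n}\otimes\det U' .
\]

Over $L$, the scheme $Y$ is obtained from $\Gamma\times_{X_2}\Gamma\subset I\times I\times X_2$ by the smooth base change of Lemma \ref{B}(2). By Lemma \ref{smooth}(1), it is smooth of dimension
\[
(m+1)+(4n-7)-2(2n-3)=m.
\]
Its normal bundle becomes $r^*\mathcal N\oplus\bar r^*\mathcal N$ over $L$, and conjugation exchanges the summands. In other words, the normal bundle is the direct image of $r^*\mathcal N$ under $Y_L\to Y$. Its determinant is the norm of $\det r^*\mathcal N$. As $U$ and $U'$ are defined on $Y$, this norm is $(\det U)^{2-2n}\otimes(\det U')^2$.

Since $\omega_T$ is trivial, \eqref{tangent} shows that $T\times_{C^\circ}X_2$ has canonical bundle $(\det U)^{2n-3}\otimes(\det U')^{-2}$. The adjunction formula gives the result.
\end{proof}

\subsection{The self-adjoint case}

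\begin{lem}\label{second}
We have $\rho(r)=\delta(c_1(\omega_Y))=0$.
\end{lem}

\begin{proof}
Let $\Xi\subset T\times X$ be the closed set where $\ell$ is an eigenline of both $r$ and $\bar r$. To have a given eigenline is a condition of codimension $n$ on $I$. So $\dim\Xi\le m-1$ by Lemma \ref{B}(2), and removing $\Xi$ does not change $\Ch_m(T\times X)$.

In the complement of $\Xi$, let $\Sigma$ be the closed subscheme defined by $r\ell=\bar r\ell$. This common line descends to an isotropic line subbundle $\ell'\subset\mathcal V$ on $\Sigma$, everywhere distinct from $\ell$. Over $K^a$, let $x$ run through the nonzero vectors on the line $\ell$. By Lemmas \ref{B}(2) and \ref{smooth}(2), the map $(x,rx,\bar rx)$ to $\widehat X^3$ is smooth near $\Sigma$. Hence $\Sigma$ is smooth of dimension $m+1$, and each of the sections
\[
r+\bar r\in H^0(\Sigma,\ell^{-1}\otimes\ell'),\qquad\langle\ ,\ \rangle\in H^0(\Sigma,\ell^{-1}\otimes\ell'^{-1})
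\]
cuts out a Cartier divisor.

The first divisor is the scheme-theoretic inverse image of $\widetilde\Delta$. It is smooth of the expected codimension, so it represents $r^*[\widetilde\Delta]$. Call the second divisor $\Pi$. The two line bundles differ by a square, so
\[
r^*[\widetilde\Delta]=[\Pi]\qquad\text{in }\Ch_m(T\times X).
\]

Next consider the bundle $\mathbb P(U)\to Y$ of lines $\ell\subset U$, with its projection $\pi\colon\mathbb P(U)\to T\times X$. The rule $x\mapsto(rx\wedge\bar rx)/\sqrt d$ defines, over $K$, a section of $\ell^{-2}\otimes\det U$ on $\mathbb P(U)$. Away from $\pi^{-1}(\Xi)$, its zero scheme is mapped isomorphically onto $\Pi$ by $\pi$. The inverse is given by $U=\ell\oplus\ell'$: this plane is totally isotropic on $\Pi$, and $r$ exchanges its two summands. In particular the zero scheme has dimension $m$, so it is a divisor. Therefore, modulo $2$,
\[
[\Pi]=\pi_*\,c_1(\ell^{-2}\otimes\det U)=\pi_*\,c_1(\det U).
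\]

Multiply by $\eta$ and apply $\delta$. We may compute $\delta$ on $\mathbb P(U)$, and then push forward to $Y$. Since $\eta$ has degree $-1$ on the fibers of $\mathbb P(U)\to Y$, we find that $\rho(r)$ is $\delta$ of the class $c_1(\det U)\in\Ch_{m-1}(Y)$. This class is $c_1(\omega_Y)$ by Lemma \ref{canonical}, and $\delta$ kills it by Lemma \ref{delta}(2).
\end{proof}

Lemmas \ref{first} and \ref{second} together prove \eqref{chain}.

\section{Proof of the main theorem}\label{final}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{reduction}, we may work in the setting of Section \ref{obs}, and we must show that $\ob_K$ is trivial. We shall use twice the following fact. In characteristic zero, the rational points of a connected linear group are Zariski dense, so each of them is a quotient of two rational points of any given dense open subset. In particular $G(L)$ is generated by regular semisimple elements. It is thus enough to show that $\ob_K$ kills $S(L)$ for every maximal torus $S\subset G_L$. Fix $S$, and take $H$, $B$ and $\gamma$ as in Section \ref{family}.

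Let $\beta$ be the class of Lemma \ref{beta}, and let $\varphi\in K(B)^*$ represent $\gamma^*\beta$. The variety $RG$ is smooth and $\Delta$ is irreducible. So, Zariski locally on $RG$, the class $\beta$ is given by a unit times the $\varepsilon$-th power of an equation of $\Delta$, for a fixed $\varepsilon\in\{0,1\}$. Thus $\dv\varphi\equiv\varepsilon\,\gamma^*\Delta$ modulo $2$. By \eqref{chain} and Lemma \ref{B}(1),
\[
\varphi=a\,\chi\,f,\qquad\text{with $a\in K^*$, $\chi$ a character of $B$, and $f\in\mathfrak N$.}
\]
On some dense open subset $B'\subseteq\gamma^{-1}(\Omega)$, the function $f$ is a square times a product of norms of units from finite \'etale covers that map to $X$. By Theorem \ref{gille}, $f(y)\in\Sn(F)$ for every field $F\supseteq K$ and every $y\in B'(F)$. Lemma \ref{beta} then shows that $\ob_F(\gamma(y))=i(a\chi(y))$ modulo $\Ker\alpha_F$ for these $y$.

For $y=(s,t)$ we have $\ob_F(\gamma(y))=\ob_F(t)$, since $\ob_F$ has abelian target. So $y\mapsto\ob_F(\gamma(y))\,i(\chi(y))^{-1}$ is a homomorphism on $B(F)$. It is constant on $B'(F)$, and hence trivial:
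\begin{equation}\label{character}
\ob_F(t)=i(\chi(s,t))\pmod{\Ker\alpha_F}\qquad\text{for all }(s,t)\in B(F).
\end{equation}

Write $\chi=N_{L/K}\circ\chi'$, with $\chi'$ a character of $H$. Over $L$, the group $B$ is the product of $H$ and its conjugate, and $\chi$ restricts to $\chi'$ on the first factor. Since $\ob_L$ is trivial, \eqref{character} for $F=L$ gives $\chi'(H(L))\subseteq\Sn(L)$. By Theorem \ref{gille},
\[
\chi(B(K))=N_{L/K}\bigl(\chi'(H(L))\bigr)\subseteq\Sn(K).
\]
Now \eqref{character} for $F=K$ shows that $\ob_K$ kills the image of $S'(L)$, which is $S(L)$.
\end{proof}

Theorem \ref{hensel} follows, since a valued field with residue characteristic different from $2$ has itself characteristic different from $2$.

\begin{rema}\label{improper}
The proof above never decomposes $h$, and so it avoids a delicate point. Let $h=h_0\perp h_1$. In the proof of \cite[Lemma~8.2]{So}, isometries $\lambda h_k\cong h_k$ over $L$ are taken to imply that $\lambda$ dies in $H^1(L,\Or^+(h_0)\times\Or^+(h_1))$. This requires \emph{proper} similitudes of both summands, and these need not exist. For example, let $D=(a,b)$ have standard generators $x,y$, suppose that $D_L$ is a division algebra, and let $h=\langle x\rangle\perp\langle cx\rangle$ with $c\in K^*$. Then $\operatorname{diag}(y,y)$ is a proper similitude of $h$ with multiplier $b$. But the multipliers of proper similitudes of $\langle x\rangle_L$ are the norms from $L(x)$, and $b$ is not one of them.
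\end{rema}

\begin{rema}
The hypothesis that $D$ is a quaternion algebra enters through the fact that $C$ is a curve. This is what lets us separate $\Theta$ from $\overline\Theta$ in Lemma \ref{frames}. We make no claim about orthogonal involutions on algebras of larger index.
\end{rema}

\end{document}
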